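\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Unbounded Sobolev orbits]{Unbounded Sobolev orbits for the defocusing NLS with a convolution potential on $\mathbb S^3$ and $\mathbb T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions of the defocusing energy-critical Schr\"odinger equation on $\mathbb S^3$, with an arbitrarily small time-independent convolution potential, whose $H^s$ norm is unbounded. The same holds for all odd powers and on $\mathbb T^d$, $d\ge2$, in particular for the cubic equation on $\mathbb T^2$. The solutions are limits of quasi-periodic solutions in which a small wave tunnels through long chains of three-wave resonances.
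\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of the defocusing equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=Vu+|u|^{p-1}u,\qquad p\in\{3,5,7,\dots\},
\end{equation}
on $\mathbb S^3$ and on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Here $V$ is a convolution potential: for some bounded real sequence $(V_a)$, it multiplies by $V_a$ the spherical harmonics of degree $a-1$, respectively the function $e^{ia\cdot x}$. The linear flow preserves every Sobolev norm, and the mass and the energy bound the $H^1$ norm of solutions of \eqref{NLS}.

\medskip

For $V=0$ and $p=5$, global regularity was proved on $\mathbb T^3$ by Ionescu-Pausader \cite{IoPa} and on $\mathbb S^3$ by Pausader-Tzvetkov-Wang \cite{PTW}. In these energy-critical problems, therefore, energy cannot reach infinite frequencies in finite time. The goal of this work is to address the corresponding question in infinite time, which was raised by Bourgain \cite{BoProb}: can a global solution on a compact manifold be unbounded in $H^s$, $s>1$?

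Growth by an arbitrarily large \emph{finite} factor was obtained for the cubic equation on $\mathbb T^2$ by Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}. It was quantified in \cite{GuKa}, extended to other powers in \cite{GHP}, and extended to convolution potentials by Guardia \cite{Gu}. Hani \cite{Ha} observed that unbounded orbits would follow if such growth could be produced near sufficiently many solutions. Near finite-gap tori this is known for $0<s<1$ \cite{GHHMP}.

Unbounded orbits are known on the noncompact spaces $\mathbb R\times\mathbb T^d$ \cite{HPTV}. On compact domains, they are known for a wave equation with a spectrally defined Laplacian and for Schr\"odinger equations with specially constructed or truncated nonlinearities \cite{Bo95,Bo96,Ha}, and for integrable models such as the Szeg\H o equation \cite{GeGr}. To our knowledge, no example was known for \eqref{NLS} on a compact manifold, whatever the potential. We prove

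\begin{theorem}\label{MainThm}
There is an absolute constant $s_0$ with the following property. Let $s\ge s_0$, let $p\ge3$ be odd and let $\beta>0$. There exist a real sequence with $\sup_a|V_a|\le\beta$ and $V_a=O(1/a)$, and a solution $u\in C(\mathbb R:H^s(\mathbb S^3))$ of \eqref{NLS}, such that
\begin{equation*}
\|u(0)\|_{H^s}\le\beta,\qquad\limsup_{t\to+\infty}\|u(t)\|_{H^s}=+\infty.
\end{equation*}
In addition, $u$ is almost periodic in $H^{s'}$ for every $s'<s$, and $\liminf_{t\to+\infty}\|u(t)-u(0)\|_{H^s}=0$.
\end{theorem}

The proof also applies on the torus, where it covers the cubic equation on $\mathbb T^2$ and the energy-critical equations on $\mathbb T^3$ and $\mathbb T^4$.

\begin{theorem}\label{TorusThm}
Theorem \ref{MainThm} holds on $\mathbb T^d$, $d\ge2$, without the assertion that $V_a$ decays.
\end{theorem}

We stress that $V$ is constructed together with $u$. We do not settle the case $V=0$. The resonances that move the energy are those of the Laplacian; the potential cancels nonlinear frequency shifts and detunes the other resonances.

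\medskip

We perturb a given quasi-periodic solution into another one which starts close to it in $H^s$ and later becomes large, and we iterate. The difficulty is that the growth has to take place \emph{on an invariant torus}, so that the solution remains under control for all times.

The first main ingredient is a growth mechanism which is nearly linear. We tune the constant mode so that it acts as a catalyst for three-wave resonances between high modes. If these have amplitude $\eps$, the resonances act at the rate $\eps$, and the nonlinear frequency shifts, of size $\eps^2$, are negligible. We then excite $n=m^3$ \emph{pump} modes of frequency at most $3N/m$. They couple the consecutive sites of a \emph{ladder} of modes which ends at frequency $N$. A wave on the ladder evolves according to a Jacobi matrix, and it oscillates between the two ends. Its amplitude has to be smaller than that of the pumps by a fixed power of $m$, while the Sobolev weight gains $m^s$. Weakly coupled ends are used in the same way for state transfer in spin chains \cite{Wo}.

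The second main ingredient is that the smallness needed for KAM theory is polynomial in $m$, although the dimension of the torus exceeds $m^3$. We first apply a KAM theorem to a Hamiltonian with many symmetries, for which only two angles matter. We apply it again to remove an error which is as small a power of $\eps$ as we wish.

We prescribe the frequencies and solve for $V$, following Moser \cite{Mo}, Bourgain \cite{Bo05} and Biasco-Massetti-Procesi \cite{BMP}. Almost periodic solutions were built from tori of increasing dimension in \cite{BoAP,Po}, and KAM tori with a bounded exchange of energy appear in \cite{HaPr}.

\medskip

Let us mention some open problems. 1) We expect that $s_0$ can be replaced by any number larger than $1$. 2) Our data belong to no space $H^{s'}$ with $s'>s$ that we can identify, and it would be interesting to have smooth data. 3) Removing $V$ would require tuning the resonances with the amplitudes of the solution alone.

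In Section \ref{SecNot}, we fix the notation. In Section \ref{SecKAM}, we prove the KAM theorem. In Section \ref{SecHigh}, we study high frequencies near a torus, and in Section \ref{SecLadder} we describe the ladders. The theorems are proved in Section \ref{SecMain}, using two lemmas which are proved in Section \ref{App}.

\section{Notations and preliminaries}\label{SecNot}

\subsection{Eigenfunctions}
It suffices to prove Theorem \ref{TorusThm} for $d=2$. On $\mathbb S^3$ we use only functions of the distance $\vartheta$ to a pole. We normalize the volume to be $1$, and set
\begin{equation*}
\begin{array}{llllll}
\mathbb T^2:&\I=\mathbb Z^2,&e_a=e^{ia\cdot x},&d_a=1,&o=0,&L=-\Delta,\\[2pt]
\mathbb S^3:&\I=\mathbb N^\ast,&e_a=\sin(a\vartheta)/\sin\vartheta,&d_a=a,&o=1,&L=1-\Delta.
\end{array}
\end{equation*}
Then $e_o=1$ and $Le_a=\lambda_ae_a$, with $\lambda_a=|a|^2$. Up to a phase, \eqref{NLS} reads
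\begin{equation}\label{NLSBis}
i\partial_tu=(L+V)u+f(u),\qquad f(u)=|u|^{p-1}u.
\end{equation}
We denote by $\Gamma$ the symmetry group generated by the phase rotations and, on $\mathbb T^2$, the translations.

For $u=\sum u_ae_a$, let $\|u\|_\W=\sum d_a|u_a|$ and $\|u\|_1=\sum|u_a|$. On $\mathbb S^3$,
\begin{equation}\label{CG}
e_ae_b=e_{|a-b|+1}+e_{|a-b|+3}+\dots+e_{a+b-1}.
\end{equation}
Hence, in both cases, $\W$ is a Banach algebra and
\begin{equation}\label{Prod}
\|hg\|_1\le\|h\|_\W\|g\|_1,\qquad\Big|\int hg_1g_2g_3\Big|\le\|h\|_\W\|g_1\|_1\|g_2\|_1\|g_3\|_1.
\end{equation}

\begin{lemma}\label{Reg}
Let $N\ge1$, $1\le N_1\le\infty$ and $k\in\mathbb N^\ast$. Let $U(\theta)$ be a periodic function of finitely many angles, analytic and bounded in $\W$ on a complex strip. Assume that
\begin{equation*}
i\omega\cdot\partial_\theta U=(L+V)U+f(U)+e,\qquad|\omega|\lesssim N^2,\quad\|V\|_{\ell^\infty}\lesssim1,\quad\|e\|_\W\lesssim N_1^{-k}.
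\end{equation*}
Then $\sum_a\min(1+|a|/N,N_1)^kd_a|U_a|\lesssim1$ on any smaller strip, uniformly in $N$ and $N_1$.
\end{lemma}

\begin{proof}
The weight $m_a=\min(1+|a|/N,N_1)$ satisfies $m_c\le m_am_b$ if $|c|\le|a|+|b|$, so $\sum m_a^jd_a|u_a|$ is an algebra norm. Also $m_a\le2(1+\lambda_a/N^2)$. Thus the equation and Cauchy's estimate allow us to pass from $j$ to $j+1\le k$.
\end{proof}

\subsection{Hamiltonians}
Let $S\subset\I$ be finite. We use variables $(\theta_a,y_a)_{a\in S}$ and $(z_a,\bar z_a)_{a\notin S}$, where the $\theta_a$ are angles. Given bounded positive weights $r_a$, we set
\begin{equation*}
|(\theta,y,z,\bar z)|=\max\Big\{\max_a|\theta_a|,\ \sum_a\frac{|y_a|}{r_a^2},\ \sum_a\frac{|z_a|}{r_a},\ \sum_a\frac{|\bar z_a|}{r_a}\Big\}.
\end{equation*}
The complex domain $D(\sigma,\varrho)$ is defined by $|\mathrm{Im}\,\theta_a|<\sigma$ and $|(0,y,z,\bar z)|<\varrho$. A Hamiltonian $P$ is a real analytic function, modulo constants. Its vector field $X_P$ is given by $\dot\theta=\partial_yP$, $\dot y=-\partial_\theta P$, $i\dot z=\partial_{\bar z}P$. We write $\|P\|$ for the supremum of $|X_P|$ on the domain, and over the parameters if there are any. The bracket $\{P,F\}$ is the derivative of $P$ along $X_F$. Its vector field is a commutator, so that $\|\{P,F\}\|\lesssim\kappa^{-1}\|P\|\|F\|$ if the domain is reduced by $\kappa$.

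Let $J_a=y_a$ for $a\in S$ and $J_a=z_a\bar z_a$ otherwise. For a sequence $\omega$, we set $\NN_\omega=\sum_{a\in\I}\omega_aJ_a$. A \emph{rotation} is a map $\theta_a\mapsto\theta_a+\psi_a$, $z_a\mapsto e^{-i\psi_a}z_a$. A \emph{monomial} is a product of $e^{ik\cdot\theta}$ and of factors $y_a,z_a,\bar z_a$. Its \emph{order} is the number of these factors, each $y_a$ being counted twice. A rotation multiplies it by $e^{-i\ell\cdot\psi}$, for an integer sequence $\ell$ called its \emph{index}. We call $\ell\cdot\omega$ its \emph{divisor}, and say that it is \emph{resonant} if $\ell\cdot\omega=0$. The \emph{jet} $\Pi P$ is the part of $P$ of order at most $2$.

\begin{lemma}\label{Hom}
Let $Q$ have order at most $K$ and depend on at most $n_0$ angles. Assume that its monomials satisfy $\ell\ne0$ and $|\ell\cdot\omega|\ge\gamma|\ell|^{-\tau}$. Then $\{\NN_\omega,F\}=Q$ has a solution with
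\begin{equation*}
\|F\|_{D(\sigma-\kappa,\varrho)}\lesssim_{K,n_0,\tau}\gamma^{-1}\kappa^{-\tau-n_0}\|Q\|_{D(\sigma,\varrho)},\qquad\tfrac14\le\varrho\le1,\quad0<\kappa<\sigma\le1.
\end{equation*}
\end{lemma}

\begin{proof}
We divide each monomial by $i\ell\cdot\omega$. The $k$-th Fourier coefficient of $X_Q$ is a polynomial map on a product of weighted $\ell^1$ spaces, bounded by $e^{-\sigma|k|}\|Q\|$. On such spaces, the norm of a polynomial of bounded degree is comparable to the supremum of the norms of its vector coefficients, in normalized variables. Since $|\cdot|$ increases with the moduli of the coordinates, the division costs at most $C_K\gamma^{-1}(K+|k|)^\tau$. It remains to sum over $k$.
\end{proof}

The sequence $\omega$ may be unbounded, and solutions are understood in the Duhamel sense. We only use flows $\varphi^t_F$ for which $F$ and $\{\NN_\omega,F\}$ both have finite norm. In this case $X_F$, conjugated by the flow of $\NN_\omega$, is $C^1$ in time. The usual computation then shows that $\varphi_F^1$ maps the solutions for
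\begin{equation}\label{Lie}
(\NN_\omega+P)\circ\varphi^1_F=\NN_\omega+P\circ\varphi^1_F+\int_0^1\{\NN_\omega,F\}\circ\varphi_F^t\,dt
\end{equation}
to solutions for $\NN_\omega+P$.

\section{Invariant tori}\label{SecKAM}

\subsection{A KAM theorem with counterterms}
Let $G$ be a group of rotations and let $B\ge2$. We assume that the $G$-invariant monomials of order at most $2$ involve only $n_0$ of the angles, and that they satisfy
\begin{equation}\label{Mel}
|\ell\cdot\omega|\ge B^{-1}|\ell|^{-\tau}\quad\text{if }\ell\ne0.
\end{equation}
Let $P(w)$ be a $G$-invariant Hamiltonian on $D(\sigma,1)$, real analytic in $w\in\ell^\infty(\I)$, $|w|<\sigma$. We assume that $\|P\|\le B$ and $B^{-1}\le\sigma\le1$.

Let $R=P(0)-\Pi P(0)$. For each $G$-invariant jet $Q$, there are a unique $G$-invariant jet $F$ without monomials of index zero and a unique $\mathfrak n(Q)\in\ell^\infty$ such that
\begin{equation}\label{LinEq}
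\Pi\{\NN_\omega+R,F\}+Q=\NN_{\mathfrak n(Q)}.
\end{equation}
Indeed, $F\mapsto\{R,F\}$ raises the order, so we can solve successively for the orders $0,1,2$ by Lemma \ref{Hom}. On the domain reduced by $\kappa$, this gives
\begin{equation}\label{LinEst}
|\mathfrak n(Q)|+\|F\|+\|\{\NN_\omega,F\}\|\le(B/\kappa)^{A_0}\|Q\|,\qquad A_0=A_0(n_0,\tau).
\end{equation}
We define an operator on $\ell^\infty$ by
\begin{equation*}
\A(P)v=\mathfrak n\big(\Pi\,\partial_wP(0)v\big).
\end{equation*}
It is polynomial in $R$ and $\partial_wP(0)$. After increasing $A_0$, the same estimates give $\|\A(P)-\A(P')\|\le B^{A_0}\|P-P'\|$ for two families as above.

\begin{proposition}\label{KAM}
There is $A=A(n_0,\tau)$ such that the following holds. Assume that $\|\A(P)^{-1}\|\le B$ and $\eta:=\|\Pi P(0)\|\le B^{-2A}$. Then there are a real $w_\ast$ and a symplectic map $\Xi:D(\sigma/2,1/2)\to D(\sigma,1)$ such that, for $|w|<\sigma/2$,
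\begin{equation*}
(\NN_\omega+P(w_\ast+w))\circ\Xi=\NN_\omega+P^\ast(w),\qquad\Pi P^\ast(0)=0.
\end{equation*}
Besides, $\|\A(P^\ast)^{-1}\|\le2B$ and
\begin{equation*}
|w_\ast|+|\Xi-\mathrm{id}|+|D\Xi-\mathrm{Id}|+\|P^\ast-P\|\le B^A\eta.
\end{equation*}
The map $\Xi$ is a limit of compositions of flows of $G$-invariant jets.
\end{proposition}

\begin{proof}
Let $v=-\A(P)^{-1}\mathfrak n(\Pi P(0))$ and $Q=\Pi P(0)+\Pi\partial_wP(0)v$, so that $\mathfrak n(Q)=0$. Let $F$ solve \eqref{LinEq}, and define $P^+$ by $\NN_\omega+P^+(w)=(\NN_\omega+P(v+w))\circ\varphi_F^1$. Reduce the domains of the variables and of $w$ by $\kappa$. From \eqref{Lie}, \eqref{LinEst} and Cauchy's estimates, we obtain for some $A_1=A_1(n_0,\tau)$ that
\begin{equation*}
\begin{split}
&|v|+\|F\|+\|P^+-P\|\le(B/\kappa)^{A_1}\eta,\\
&\|P^+(0)-P(0)-\partial_wP(0)v-\{\NN_\omega+R,F\}\|\le(B/\kappa)^{A_1}\eta^2,
\end{split}
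\end{equation*}
provided that $(B/\kappa)^{A_1}\eta\le1$. The jet of $P(0)+\partial_wP(0)v+\{\NN_\omega+R,F\}$ vanishes by \eqref{LinEq}.

We iterate with $\kappa_j=2^{-j-2}\sigma$. The successive jets satisfy $\eta_{j+1}\le(2^jB)^{A_2}\eta_j^2$, with $A_2=A_2(n_0,\tau)$. If $A$ is large, all the increments are summable, with sum at most $B^{A/2}\eta$. In particular $\|P_j\|\le2B$ and $\|\A(P_j)^{-1}\|\le2B$ at each step, so that the iteration continues. The maps and the vector fields converge uniformly, which preserves the conjugacy.
\end{proof}

\subsection{Admissible tori}

\begin{definition}\label{Adm}
An admissible torus consists of finite sets $S\subset\Sigma\subset\I$ with $o\in S$, a real sequence $\omega$, and bounded real analytic families $V(w)\in\ell^\infty$, $P(w)$, $\Phi_w$, defined for $w$ near $0$ in $\ell^\infty$. Here $P(w)$ and the $\W$-valued map $\Phi_w$ are defined on some $D(\sigma,\varrho)$, with weights $r_a=1/d_a$. We require the following.

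(i) $\omega_a=\lambda_a$ for $a=o$ and for $a\notin\Sigma$. For some $\gamma\in(0,1]$ and $\tau\geq 0$,
\begin{equation}\label{Dio}
\mathrm{dist}(\ell\cdot\omega,\mathbb Z)\ge\gamma|\ell|^{-\tau},\qquad0\ne\ell\in\mathbb Z^{\Sigma\setminus\{o\}}.
\end{equation}

(ii) $\Phi_w$ maps the solutions for $\NN_\omega+P(w)$ to solutions of \eqref{NLSBis} with potential $V(w)$.

(iii) $\Gamma$ acts continuously by rotations, $P$ is invariant and $\Phi_w$ is equivariant. The functions $e^{-i\theta_o}$ and $z_a$, $a\notin\Sigma$, transform as $u_o$ and $u_a$ do.

(iv) $\Pi P(0)=0$, and $\A(P)$ is invertible.
\end{definition}

The operator $\A(P)$ is well defined, with $G=\Gamma$, because of the next lemma.

\begin{lemma}\label{Div}
Assume (i) and (iii). Every nonzero divisor has modulus at least $\gamma|\ell|^{-\tau}$. A resonant $\Gamma$-invariant monomial of order at most $2$ has index zero.
\end{lemma}

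\begin{proof}
By \eqref{Dio}, we may assume that $\ell$ vanishes on $\Sigma\setminus\{o\}$. The divisor is then an integer. By phase invariance, it equals $\sum_{a\notin\Sigma}\ell_a(\lambda_a-\lambda_o)$. Since $\lambda_a>\lambda_o$, the only case left is $z_a\bar z_b$ with $\lambda_a=\lambda_b$. On $\mathbb S^3$ this gives $a=b$. On $\mathbb T^2$, so does the invariance by translations.
\end{proof}

We write $U(\theta)=\Phi_0(\theta,0,0)$. Then $U(\omega t)$ solves \eqref{NLSBis} with $V=V(0)$, and it is smooth by Lemma \ref{Reg}. Let $\zeta_a(\theta)$ be the coefficient of $e_a$ in $\partial_{z_a}\Phi_0(\theta,0,0)$. Given $\rho>0$, we define the \emph{defect}
\begin{equation*}
\mathfrak d=\rho^{-1}\sup_\theta\|U(\theta)-\rho e^{-i\theta_o}\|_\W+\limsup_{|a|\to\infty}\,\sup_\theta|\zeta_a(\theta)-1|,
\end{equation*}
where $\theta$ is real.

\begin{lemma}\label{First}
For small $\rho$ there is an admissible torus such that $\mathfrak d$, $\|V(0)\|_{\ell^\infty}$ and $\sup_\theta\|U(\theta)\|_{H^s}$ tend to $0$ with $\rho$.
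\end{lemma}

\begin{proof}
Take $S=\Sigma=\{o\}$, $\omega=\lambda$, $V(w)=w$, $u_o=\sqrt{\rho^2+y_o}\,e^{-i\theta_o}$ and $u_a=z_a$ otherwise. With the weights $r_a=\rho/(2d_a)$, the Hamiltonian of \eqref{NLSBis} is $\NN_\lambda+\NN_w+O(\rho^{p-1})$. We apply Proposition \ref{KAM} with $B$ independent of $\rho$. The bound in $H^s$ follows from Lemma \ref{Reg} and interpolation.
\end{proof}

\section{High frequencies}\label{SecHigh}

In this section we fix an admissible torus. The constants may depend on it.

\begin{lemma}[Normal form]\label{BNF}
Let $K\ge10$. After composing $\Phi_w$ with an equivariant symplectic map and changing the parameter $w$, we may assume that
\begin{equation*}
P(w)=\NN_w+Z(w)+\mathcal R(w),\qquad|X_{\mathcal R}|\lesssim(|y|+\|z\|_\W+\|\bar z\|_\W+|w|)^K,
\end{equation*}
on $D(\sigma/2,\varrho_K)$, where the polynomial $Z$ consists of resonant $\Gamma$-invariant monomials of order at least $3$. This does not change $U$, $V(0)$ or $\mathfrak d$.
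\end{lemma}

\begin{proof}
Let $F(w)$ solve \eqref{LinEq} with $Q=\Pi\partial_wP(0)w$. After composition with $\varphi^1_{F(w)}$, we have $\Pi P(w)=\NN_{\A(P)w}+O(|w|^2)$.

Define the degree of a term as its order plus three times its degree in $w$. All the terms of $P$ have degree at least $3$, and a bracket lowers the sum of the degrees by $2$. By Lemmas \ref{Hom} and \ref{Div}, we can thus remove successively the nonresonant terms of degrees $3,\dots,3K+3$. The generating terms have order at least $3$ or are $O(|w|^2)$, so they do not change the part of the jet which is linear in $w$. By Lemma \ref{Div}, the resonant jet is $\NN_{\tilde w}$ with $\tilde w=\A(P)w+O(|w|^2)$. We take $\tilde w$ as the new parameter.

At $w=0$ these maps fix the points $(\theta,0,0)$. Their only effect on $\partial_{z_a}\Phi_0$ at these points is to add
\begin{equation}\label{Corr}
\chi_a(\theta)\cdot\partial_\theta U,
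\end{equation}
where $\chi_a$ is the coefficient of $yz_a$ in the generating function of degree $3$. Since $|\chi_a|\lesssim d_a$ and $U$ is smooth, $\mathfrak d$ is unchanged.
\end{proof}

We now use this chart. Let $E_a(\theta)$ be the derivative of the pair $(u,\bar u)$ with respect to $z_a$, at $y=z=w=0$. For $a\notin\Sigma$, the terms linear in $z_a$ in \eqref{NLSBis} give
\begin{equation}\label{Floq}
(i\omega\cdot\partial_\theta+\lambda_a)E_a=\mathcal ME_a,
\end{equation}
where $\mathcal M(\theta)$ is the differential at $U(\theta)$ of
\begin{equation*}
(u,\bar u)\mapsto\big((L+V)u+f(u),\,-\overline{(L+V)u+f(u)}\big).
\end{equation*}
We write $E_a=(\zeta_ae_a,0)+E_a^\perp$. We say that $a\to\infty$ \emph{regularly} if $|a|\to\infty$ and if, on $\mathbb T^2$, $|a\cdot v|\to\infty$ for each $v\in\mathbb Z^2\setminus\{0\}$.

\begin{lemma}\label{Dress}
Let $a\to\infty$ regularly. Uniformly for real $\theta$, there holds that $\|E_a^\perp\|_1=O(1/a)$ on $\mathbb S^3$, and that $\|E_a^\perp\|_1+|a|^{-s}\|E^\perp_a\|_{H^s}\to0$ on $\mathbb T^2$.
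\end{lemma}

\begin{proof}
By analyticity, the $k$-th Fourier coefficient of $E_a$ is $O(d_ae^{-c|k|})$ in $\W$. We move $L+V$ to the left of \eqref{Floq}. The coefficient of $e^{ik\cdot\theta}e_b$ is then multiplied by
\begin{equation}\label{Mult}
\lambda_a-k\cdot\omega\mp\lambda_b+O(1),
\end{equation}
with the upper sign for the first component. On the right remains a multiplication operator. By \eqref{Prod}, it is bounded for the $\ell^1$ norm in $(k,b)$, which we denote by $|\!|\!|\cdot|\!|\!|$.

On $\mathbb S^3$, the coefficients of $E_a^\perp$ with $|k|\le\log^2a$ have multipliers of size at least $a$. The other coefficients have sum $O(1/a)$. Hence $|\!|\!|E_a^\perp|\!|\!|\lesssim(|\!|\!|E_a|\!|\!|+1)/a$. This suffices, since $|\!|\!|\zeta_ae_a|\!|\!|\lesssim1$.

On $\mathbb T^2$, equivariance forces $b=a+v(k)$, with $v$ linear. For fixed $k$, \eqref{Mult} tends to infinity, except for the first component when $v(k)=0$. We conclude by dominated convergence.
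\end{proof}

We call $(a,b,c)$ a \emph{link} if $a,b,c$ are distinct and
\begin{equation}\label{Link}
\lambda_a+\lambda_b=\lambda_c+\lambda_o,\qquad\int e_ae_b\bar e_c=1.
\end{equation}

\begin{lemma}\label{Coupling}
There is $\mathfrak d_0=\mathfrak d_0(p)\in(0,1/4)$ such that the following holds if $\mathfrak d<\mathfrak d_0$. Let $(a,b,c)$ be a link whose entries tend to infinity regularly, and let $g$ be the coefficient of $e^{i\theta_o}z_az_b\bar z_c$ in $Z(0)$. Then, eventually,
\begin{equation*}
g_\ast/2\le|g|\le2g_\ast,\qquad g_\ast=\tfrac14(p^2-1)\rho^{p-2}.
\end{equation*}
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{Div}, the only component of $X_{Z(0)}$ which contains the quadratic term $z_az_b$ is $\dot z_c$. Let $Y(\theta)$ be the coefficient of $z_az_b$ in $(u,\bar u)$. Then
\begin{equation*}
(i\omega\cdot\partial_\theta+\lambda_a+\lambda_b)Y+ge^{i\theta_o}E_c=\mathcal MY+\mathcal S,
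\end{equation*}
where $\mathcal S$ is the second differential of $(f,-\bar f)$ at $U$, applied to $(E_a,E_b)$.

The derivative $E_c^\ast$ with respect to $\bar z_c$ is obtained by conjugating and exchanging the components of $E_c$. It satisfies $(i\omega\cdot\partial_\theta-\lambda_c)E_c^\ast=\mathcal ME_c^\ast$. The operator $\mathcal M$ is skew for the bilinear form $\Omega(h,h')=\int(h_1h'_2-h_2h'_1)$, and the equations show that $Y$ and $E^\ast_c$ lie in its domain. Using \eqref{Link}, we get
\begin{equation*}
i\omega\cdot\partial_\theta\big[e^{-i\theta_o}\Omega(Y,E_c^\ast)\big]=e^{-i\theta_o}\Omega(\mathcal S,E_c^\ast)-g\,\Omega(E_c,E_c^\ast).
\end{equation*}
We take the mean $\langle\cdot\rangle$ in $\theta$. By Lemma \ref{Dress} and \eqref{Prod},
\begin{equation*}
g\,\big(\langle|\zeta_c|^2\rangle+o(1)\big)=\Big\langle e^{-i\theta_o}\zeta_a\zeta_b\bar\zeta_c\int\partial_u^2f(U)\,e_ae_b\bar e_c\Big\rangle+o(1).
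\end{equation*}
Finally, $\partial_u^2f(U)=g_\ast(e^{i\theta_o}+O_p(\mathfrak d))$ in $\W$.
\end{proof}

\section{Ladders}\label{SecLadder}

Let $m$ be a large integer and let $n=m^3$.

\begin{lemma}\label{Ladder}
There is a sequence of sets $\Lambda=\{a_1,\dots,a_n,c_0,\dots,c_n\}\subset\I$ of $2n+1$ elements, all tending to infinity regularly, such that each $(a_j,c_{j-1},c_j)$ is a link. With $N=|c_n|$, all the elements have size at least $c(m)N$, and
\begin{equation*}
|a_j|\le3N/m,\qquad|c_0|\le N/m,\qquad|c_j|\le N.
\end{equation*}
\end{lemma}

\begin{proof}
On $\mathbb T^2$, identify $\mathbb Z^2$ with $\mathbb Z[i]$ and set
\begin{equation*}
c_j=X(1+i/m)^j,\qquad a_j=ic_{j-1}/m,\qquad X\in m^n\mathbb Z[i].
\end{equation*}
We let $X\to\infty$ in such a way that the directions of all these points converge to irrational directions. On $\mathbb S^3$, let $\xi=(m^2+1)/(m^2-1)$ and $\xi'=2m/(m^2-1)$. Then $\xi^2=1+\xi'^2$ and $m(\xi-1)=\xi'$. We set
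\begin{equation*}
c_j=m+X\xi^j,\qquad a_j=1+X\xi'\xi^{j-1},\qquad X\in(m^2-1)^n\mathbb N.
\end{equation*}
Thus $a_j^2+c_{j-1}^2=c_j^2+1$. This implies the triangle inequalities and the parity condition in \eqref{CG}, hence \eqref{Link}. The elements are distinct for large $X$, because $m^{-2}$ is not an integer power of $1+m^{-2}$, and $\xi'$ is not an integer power of $\xi$. The bounds are immediate.
\end{proof}

We denote by $\mathbf 1_0,\dots,\mathbf 1_n$ the canonical basis of $\mathbb R^{n+1}$, and we set $b_+=\cos(\pi/8)$, $b_-=\sin(\pi/8)$. The next lemma is proved in Section \ref{App}.

\begin{lemma}\label{Jacobi}
There are $h_1,\dots,h_n\in[n^{-10},1]$, a sign $\varsigma$, and a cube $\mathcal Q\subset\mathbb R^{n+1}$ of side $n^{-32}$ with the following property. For each $\mu\in\mathcal Q$ there are $D_0,\dots,D_n\in[-2,2]$ such that the form
\begin{equation*}
\sum_{j=0}^nD_j|q_j|^2+2\sum_{j=1}^nh_j\,\mathrm{Re}(q_{j-1}\bar q_j)
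\end{equation*}
has the eigenvalues $\mu_\nu$, with real orthonormal eigenvectors $\phi_\nu$. The matrix $(\phi_\nu(j)^2)_{\nu,j}$ has an inverse of norm $O(n)$ on $\ell^\infty$. Two of the eigenvectors satisfy, in $\ell^2$,
\begin{equation*}
\phi_+=b_+\mathbf 1_0+\varsigma b_-\mathbf 1_n+O(n^{-8}),\qquad\phi_-=b_-\mathbf 1_0-\varsigma b_+\mathbf 1_n+O(n^{-8}).
\end{equation*}
\end{lemma}

\section{Unbounded orbits}\label{SecMain}

\subsection{Induction on tori}
The main step is the following.

\begin{proposition}\label{Step}
There is an absolute constant $s_0$ such that the following holds for $s\ge s_0$. Consider an admissible torus with $\mathfrak d<\mathfrak d_0$, with potential $V=V(0)$ and solution $u(t)=U(\omega t)$. For each $\beta\in(0,1)$, there is an admissible torus with $\mathfrak d'<\mathfrak d_0$ whose potential $V'$ and solution $u'$ satisfy
\begin{equation*}
\begin{split}
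&\|V'-V\|_{\ell^\infty}+\sup_{t\in\mathbb R}\|u'(t)-u(t)\|_{H^{s-\beta}}+\sup_{|t|\le1/\beta}\|u'(t)-u(t)\|_{H^s}\le\beta,\\
&\sup_{t>0}\|u'(t)\|_{H^s}>1/\beta.
\end{split}
\end{equation*}
\end{proposition}

On the sphere we need a complement, which is proved in Section \ref{App}.

\begin{lemma}\label{Decay}
On $\mathbb S^3$, assume that $\rho$ is small, $\mathfrak d<\mathfrak d_0$ and $\|V\|_{\ell^\infty}<1/2$. Then $V_a$ has a limit $V_\infty$, and $\mathfrak m(V)=\sup_aa|V_a-V_\infty|$ is finite. In Proposition \ref{Step}, we can ensure that $\mathfrak m(V')\le\max(\mathfrak m(V)+\beta,1)$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{MainThm} and \ref{TorusThm}]
We start from Lemma \ref{First}, with $\rho$ small, and we apply Proposition \ref{Step} repeatedly, with parameters $\beta_j\le2^{-j-4}\min(\beta,1)$. This gives potentials $V^j$ and quasi-periodic solutions $u^j$. Once $u^j$ is constructed, recurrence provides times $t_j,t_j'\ge j$ such that
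\begin{equation*}
\|u^j(t_j)\|_{H^s}\ge2^j,\qquad\|u^j(t'_j)-u^j(0)\|_{H^s}\le2^{-j}.
\end{equation*}
We take all the later $\beta_i$ smaller than $1/t_j$ and $1/t_j'$.

Then $V^j$ converges in $\ell^\infty$. The solutions $u^j$ converge locally uniformly in time in $H^s$, and uniformly on $\mathbb R$ in $H^{s'}$ for each $s'<s$. The limit $u$ solves \eqref{NLSBis} and is almost periodic in $H^{s'}$. It is within $2^{-j}$ of $u^j$ in $H^s$ at the times $0,t_j,t'_j$. On $\mathbb S^3$, Lemma \ref{Decay} gives $V_a-V_\infty=O(1/a)$, and we remove $V_\infty$ by a phase rotation.
\end{proof}

\subsection{Proof of Proposition \ref{Step}}
We choose first $m$, then the order $K$ in Lemma \ref{BNF}, and finally we let $N\to\infty$ in Lemma \ref{Ladder}. In particular $\Lambda\cap\Sigma=\emptyset$. The symbols $O(\cdot)$ and $o(\cdot)$ now refer to this limit and may depend on $m$ and $K$. The constants in $\lesssim$ are independent of $m,K,N$, and the exponents $C,C_1$ are absolute. We set
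\begin{equation*}
\eps=N^{-s},\qquad\alpha=M\eps,\qquad\delta=n^{C_1}\alpha,\qquad M=10\big(\beta^{-1}+\sup_\theta\|U(\theta)\|_{H^s}\big).
\end{equation*}
The wave on the ladder will have amplitude $\alpha$, and the pumps will act on it at the rate $\delta$. The exponent $C_1$ is fixed in Step 3, and $s_0=3C_1+20$.

Let $g_j$ be the coefficient of the link $(a_j,c_{j-1},c_j)$ in $Z(0)$. By Lemma \ref{Coupling}, we may assume that $n^{-1}\le|g_j|\le n$.

\medskip

{\bf Step 1: frequencies.} Let $\mathcal T\simeq\mathbb T^{n+1}$ be the group of the rotations supported on $\Lambda$ which satisfy
\begin{equation}\label{Rel}
\psi_{c_j}=\psi_{c_{j-1}}+\psi_{a_j}-\psi_o,\qquad1\le j\le n.
\end{equation}
Let $G$ be generated by $\mathcal T$, $\Gamma$ and the flow of $\NN_\omega$. All the elements of $G$ satisfy \eqref{Rel}.

Let $x$ belong to the Lie algebra of $\mathcal T$, with $x_{c_0},x_{a_1},\dots,x_{a_n}\in[0,1]$, and let $\mu\in\mathcal Q$. We set $\Sigma'=\Sigma\cup\Lambda$, and we relabel the $n+1$ sites $c_j$ by the indices $\nu$ of Lemma \ref{Jacobi}. The new frequencies are $\omega'_a=\omega_a$ for $a\notin\Lambda$, and
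\begin{equation*}
\omega'_{a_j}=\lambda_{a_j}+\eps^{1/2}x_{a_j},\qquad\omega'_\nu=\lambda_{c_0}+\eps^{1/2}x_{c_0}+\delta\mu_\nu.
\end{equation*}
For each large $N$, we choose $(x,\mu)$ with three properties.

(a) The vector $(x_{c_0},x_{a_1},\dots,x_{a_n})$ is Diophantine, with constants depending only on $n$.

(b) $|\ell\cdot\mu|\ge n^{-40}|\ell|^{-2}$ if $\ell\ne0$, $\sum_\nu\ell_\nu=0$ and $\sum_{\nu\ne\pm}|\ell_\nu|\le2$.

(c) $\omega'$ satisfies \eqref{Dio} on $\Sigma'$, with $\gamma'=\eps^2$ and $\tau'=\max(\tau,|\Sigma'|+1)$.

To see that this is possible, take $(x,\mu)$ uniformly at random. With suitable constants, (a) has probability at least $3/4$. In (b) there are $\lesssim n^2$ vectors for each value of $\ell_+$, so (b) fails with probability $\lesssim n^{-6}$. In (c) we only need to consider those $\ell$ which do not vanish on $\Lambda$. Then $\ell\cdot\omega'$ is affine in $(x,\mu)$, with some partial derivative of modulus at least $\eps$. Hence (c) fails with probability $O(\eps\sum_\ell|\ell|^{-\tau'})=o(1)$.

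\medskip

{\bf Step 2: averaging.} We set $w=\eps^{1/2}x+w'$, with $|w'|<N\eps$, and we use the weights $r_a=N^2\eps/d_a$. Let $Z_3$ be the part of order $3$ of $Z(0)$. It contains no monomial $yz$ or $y\bar z$, by Lemma \ref{Div}. By homogeneity,
\begin{equation*}
\|Z_3\|=O(N^2\eps),\qquad\|Z(w)-Z_3\|=O(N^4\eps^{3/2}),\qquad\|\mathcal R\|=O(\eps^{K/2-2}).
\end{equation*}

The group $\mathcal T$ acts analytically on finitely many coordinates. On a smaller domain, the Fourier coefficients of a Hamiltonian $Q$ for this action therefore decay exponentially. If $\overline Q$ denotes the mean over $\mathcal T$, then by (a) the equation $\{\eps^{1/2}\NN_x,F\}=\overline Q-Q$ has a solution with $\|F\|=O(\eps^{-1/2}\|Q-\overline Q\|)$.

We apply this to $Q=Z(w)$ and iterate finitely many times. Each step reduces the part which is not $\mathcal T$-invariant by a factor $O(N^2\eps^{1/2})$. All the generating functions are invariant under $\Gamma$ and under the flow of $\NN_\omega$. We obtain a symplectic map $\Theta$ on $D(\sigma/4,1/2)$, analytic in $w'$, with
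\begin{equation}\label{Theta}
|\Theta-\mathrm{id}|+|D\Theta-\mathrm{Id}|=O(N^2\eps^{1/2}),
\end{equation}
which transforms the Hamiltonian into
\begin{equation}\label{Avg}
\NN_{\omega+\eps^{1/2}x}+\big[\NN_{w'}+\overline{Z_3}+Z'\big]+O(\eps^{K/2-2}).
\end{equation}
Here $Z'$ is $G$-invariant and $\|Z'\|=O(N^4\eps^{3/2})$.

We now identify $\overline{Z_3}$. The variable $z_{c_j}$ has character $\psi_{c_0}+\psi_{a_1}+\dots+\psi_{a_j}$ under $\mathcal T$. Thus an invariant cubic monomial cannot have exactly one factor in $\Lambda$. If it has exactly two, they form $|z_a|^2$, and the monomial is not resonant, by Lemma \ref{Div}. If it has three, it is one of our $n$ links or its conjugate. Hence
\begin{equation*}
\overline{Z_3}=2\,\mathrm{Re}\sum_{j=1}^ng_je^{i\theta_o}z_{a_j}z_{c_{j-1}}\bar z_{c_j}+Z'',
\end{equation*}
where $Z''$ is cubic in the variables $z_a,\bar z_a$ with $a\notin\Lambda$.

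\medskip

{\bf Step 3: the symmetric torus.} Let $I_j=\delta^2h_j^2/|g_j|^2$. We set
\begin{equation*}
\begin{split}
&z_{a_j}=\sqrt{I_j+Y_j}\,e^{-i\theta_{a_j}},\qquad Y_j=y_{a_j}-\sum_{l\ge j}|q_l|^2,\\
&z_{c_j}=q_j\exp\Big(-i\sum_{1\le l\le j}(\theta_{a_l}-\theta_o-\arg g_l)\Big),
\end{split}
\end{equation*}
and we replace $y_o$ by $y_o+\sum_jj|q_j|^2$. We then write
\begin{equation*}
q=\sum_\nu z_\nu\phi_\nu,\qquad z_\pm=\sqrt{\alpha^2b_\pm^2+y_\pm}\,e^{-i\theta_\pm}.
\end{equation*}
These changes of variables are symplectic. The new set of angles is $S'=S\cup\{a_1,\dots,a_n,+,-\}$. By \eqref{Rel}, $G$ still acts by rotations, and all the $z_\nu$ transform as $z_{c_0}$ did.

We work on $D(1/n,1)$, with the weights $r_a=\alpha/10$ for $a\in S\cup\Lambda$ and $r_a=\eps/(Nd_a)$ otherwise. This domain is mapped into that of $\Theta$, and the norms of Hamiltonians are multiplied by $O(N^4)$. Consequently $\|Z'\|=O(N^8\eps^{3/2})=o(\delta)$. By homogeneity, also $\|Z''\|=O(\eps/N)=o(\delta)$.

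We introduce a new parameter $v$, $|v|<1/n$, by
\begin{equation*}
w'_{c_j}-\sum_{1\le l\le j}(w'_{a_l}-w'_o)=\delta(D_j+v_{c_j}),\qquad w'_a=\delta v_a\ \text{ for the other }a.
\end{equation*}
By Lemma \ref{Jacobi}, the bracket in \eqref{Avg} becomes $\delta(\NN_\mu+P_1(v))$, where $\mu$ is extended by $0$ and
\begin{equation*}
\begin{split}
P_1(v)={}&\sum_{a\notin\{c_0,\dots,c_n\}}v_aJ_a+\sum_jv_{c_j}|q_j|^2\\
&+2\sum_jh_j\Big(\sqrt{1+Y_j/I_j}-1\Big)\mathrm{Re}(q_{j-1}\bar q_j)+o(1).
\end{split}
\end{equation*}
The first line has norm at most $n^C$. Its operator $\A$ is the direct sum of the identity and of $(\phi_\nu(j)^2)$. The second line has norm at most $n^C\alpha^2/\delta^2=n^{C-2C_1}$ for large $N$.

We check \eqref{Mel} for $\mu$ and $G$. A $\mathcal T$-invariant monomial does not involve the angles $\theta_{a_j}$, and it has $\sum_\nu\ell_\nu=0$. Its factor in the ladder variables is then $G$-invariant. So if the monomial is $G$-invariant and has order at most $2$, its other factor has index zero, by Lemma \ref{Div}. Thus only the angles $\theta_\pm$ occur, and \eqref{Mel} follows from (b).

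We may therefore apply Proposition \ref{KAM} with $n_0=\tau=2$ and $B=n^C$, provided that $C_1$ is a large absolute constant. We obtain $P_1^\ast$ and a $G$-equivariant map $\Xi_1$ such that
\begin{equation}\label{Xi1}
|\Xi_1-\mathrm{id}|+|D\Xi_1-\mathrm{Id}|\le n^{-2}.
\end{equation}
For $a\notin\Sigma'$, the invariant jets depend on $z_a$ only through $|z_a|^2$. Hence $\Xi_1$ also commutes with the rotation of $z_a$ alone.

\medskip

{\bf Step 4: the exact torus.} The map $\Xi_1$ commutes with the flow of the first term in \eqref{Avg}. The full Hamiltonian has thus become
\begin{equation*}
\NN_{\omega'}+\delta P_1^\ast(v)+O(\eps^{K/2-3}),\qquad\Pi P_1^\ast(0)=0.
\end{equation*}
We halve the weights and apply Proposition \ref{KAM} with the group $\Gamma$, $n_0=|S'|$, $\tau=\tau'$ and $B=\eps^{-3}$. Condition \eqref{Mel} follows from (c) and Lemma \ref{Div}. By uniqueness in \eqref{LinEq}, the operator $\A(\delta P_1^\ast)$ for $(\omega',\Gamma)$ is $\delta$ times the operator $\A(P_1^\ast)$ for $(\mu,G)$. Its inverse is therefore $O(\eps^{-1})$.

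The exponent $A(|S'|,\tau')$ depends neither on $K$ nor on $N$. If $K$ is large, the remainder preserves the invertibility of $\A$ and satisfies the smallness condition. We obtain a map $\Xi_2$ with
\begin{equation}\label{Xi2}
|\Xi_2-\mathrm{id}|+|D\Xi_2-\mathrm{Id}|=O(\eps^{10}).
\end{equation}
The composition of all our maps defines an admissible torus $U'$ with frequencies $\omega'$, and
\begin{equation}\label{Vdiff}
\|V'-V\|_{\ell^\infty}=O(\eps^{1/2}).
\end{equation}
Note that $U'$ is bounded in $\W$ on a strip, with bound and width independent of $N$.

\medskip

{\bf Step 5: Sobolev norms.} Let $\theta'$ be a real point of the new torus, and write $U'(\theta')=\Phi_w(\theta,y,z)$ in the chart of Lemma \ref{BNF}. By \eqref{Theta}, \eqref{Xi1} and \eqref{Xi2}, we have $|\theta_a-\theta'_a|\lesssim n^{-2}$ for $a\in S$, $y=O(\eps^2)$, and $\sum_{a\notin\Lambda}d_a|z_a|=O(\eps/N)$. Moreover $|z_{a_j}|\le2n\delta$ and
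\begin{equation}\label{Beat}
\Big(\sum_j\big||z_{c_j}|-\alpha|\mathfrak q_j|\big|^2\Big)^{1/2}\lesssim\frac\alpha{n^2},\qquad\mathfrak q=b_+e^{-i\theta'_+}\phi_++b_-e^{-i\theta'_-}\phi_-.
\end{equation}
We claim that, uniformly in $\theta'$,
\begin{equation}\label{Main}
\Big\|U'(\theta')-U(\theta)-\sum_{a\in\Lambda}z_a\zeta_a(\theta)e_a\Big\|_{H^s}=o(1).
\end{equation}

Let $N_1=N^{1+1/(2s)}$, and let $\pi_\le$ be the projection on the modes $|a|\le N_1$. Since the frequencies of $U'$ are $O(N^2)$, Lemma \ref{Reg} gives $\|(1-\pi_\le)U'\|_{H^s}=o(1)$. On the other hand, $\|\pi_\le h\|_{H^s}\lesssim N^{s+1/2}\|h\|_1$, so that errors $O(\eps/N)$ in $\|\cdot\|_1$ are negligible.

Set $U_w(\theta)=\Phi_w(\theta,0,0)$. By Taylor's formula, $U'(\theta')-U_w(\theta)$ is the first component of $\sum_{a\in\Lambda}(z_aE_a+\bar z_aE_a^\ast)$, up to $O(\eps/N)$ in $\W$. The contribution of $E_a^\perp$ is negligible by Lemma \ref{Dress}. Finally, by Lemma \ref{BNF}, $U_w$ solves the equation in Lemma \ref{Reg} with bounded frequencies and with error $O(\eps^{K/2})$. Hence
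\begin{equation}\label{Uw}
\sum_a\min(1+|a|,N_1)^{s+1}d_a|(U_w)_a|=O(1)
\end{equation}
on a fixed strip. Since $U_w\to U$ in $\W$, we get $\pi_\le U_w\to U$ in $H^s$. This proves \eqref{Main}.

We now take $\theta'=\omega't$. Then $\|U(\theta)-u(t)\|_{H^s}\lesssim n^{-2}$. Besides, $1/2\le|\zeta_a|\le2$ on $\Lambda$. The sum in \eqref{Main} is $O(N^{-\beta})$ in $H^{s-\beta}$. In $H^s$, the pumps contribute
\begin{equation*}
\lesssim n^2\delta(3N/m)^s\lesssim m^{3C_1+6-s}.
\end{equation*}
For $|t|\le1/\beta$, we have $\theta'_+-\theta'_-=\delta(\mu_+-\mu_-)t=o(1)$. By Lemma \ref{Jacobi}, $\mathfrak q$ is then within $1/n$ of $e^{-i\theta'_+}\mathbf 1_0$. By \eqref{Beat}, the ladder contributes $\lesssim m^{-s}+n^{-1}$ in $H^s$. With \eqref{Vdiff}, this gives the first estimate of Proposition \ref{Step} if $m$ is large.

At the time $t=\pi/(\delta|\mu_+-\mu_-|)$, on the contrary, $|\mathfrak q_n|$ is close to $2b_+b_-=1/\sqrt2$. Thus $|z_{c_n}|\ge\alpha/2$, and
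\begin{equation*}
\|u'(t)\|_{H^s}\ge M/4-\sup_\theta\|U(\theta)\|_{H^s}-o(1)>1/\beta.
\end{equation*}

\medskip

{\bf Step 6: the defect.} By \eqref{Main}, the first term of the defect increases by $\lesssim n^{-2}$. Let $|a|\ge N^3$. We compute $\zeta'_a$ by following the vector $\partial_{z_a}$ through the successive maps.

The effect of $\Xi_2$ is negligible, by \eqref{Xi2} and Cauchy's estimates. At $z_a=0$, the map $\Xi_1$ multiplies $\partial_{z_a}$ by a number within $n^{-2}$ of $1$. The changes of variables of Step 3 fix this vector. By \eqref{Theta}, $\Theta$ adds to it a vector whose components are $o(d_a)$ in $y$ and in $z,\bar z\in\W$, and $O(d_a\eps^{-1/2})$ in $\theta$. By \eqref{Uw}, the coefficient of $e_a$ in $\partial_\theta\Phi_w(\theta,y,z)$ is $O(N^2\eps/d_a)$. Therefore
\begin{equation}\label{Zeta}
|\zeta'_a(\theta')-\zeta_a(\theta)|\le2n^{-2}+o(1),\qquad\text{uniformly for }|a|\ge N^3.
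\end{equation}
Hence $\mathfrak d'<\mathfrak d_0$ if $m$ is large. This completes the proof of Proposition \ref{Step}.\qed

\section{Appendix}\label{App}

\subsection{Proof of Lemma \ref{Jacobi}}
Let $h_1=h_n=h:=n^{-10}$, and $h_j=1$ otherwise. We start with $D_{n-1}=1$ and $D_j=0$ for $1\le j\le n-2$. The interior block $\mathcal J$, on the sites $1,\dots,n-1$, has eigenvalues $2\cos\kappa_\nu$ and eigenvectors
\begin{equation*}
\phi^0_\nu(j)=\frac{2\sin(j\kappa_\nu)}{\sqrt{2n-1}},\qquad\kappa_\nu=\frac{(2\nu-1)\pi}{2n-1},\qquad1\le\nu\le n-1.
\end{equation*}
These eigenvalues are separated by $\gtrsim n^{-2}$ and have modulus $\gtrsim n^{-1}$. We have $\phi_\nu^0(j)^2=2(1-\cos2j\kappa_\nu)/(2n-1)$, and the integers $\pm(2\nu-1)$ cover the nonzero residues modulo $2n-1$. By discrete Fourier inversion, the matrix $(\phi^0_\nu(j)^2)$ has an inverse of norm $O(n)$.

Expanding along the last row, we find that $\det\mathcal J=\pm1$. Hence $(\mathcal J^{-1})_{1,n-1}=-\varsigma$ for some sign $\varsigma$. We choose
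\begin{equation*}
D_0=h^2\big((\mathcal J^{-1})_{1,1}+1\big),\qquad D_n=h^2\big((\mathcal J^{-1})_{n-1,n-1}-1\big).
\end{equation*}
For a spectral parameter of size $O(h^2)$, the elimination of the interior sites leaves on the sites $0,n$ the matrix
\begin{equation*}
h^2\begin{pmatrix}1&\varsigma\\ \varsigma&-1\end{pmatrix}+O(h^4n^2).
\end{equation*}
This gives two eigenvalues close to $\pm\sqrt2h^2$. Their eigenvectors have interior components $O(hn)$, and have the stated form. The other eigenvectors are $\phi_\nu^0+O(hn^2)$.

All the spectral gaps are at least $n^{-20}$. If we change the $D_j$ by at most $n^{-30}$, the eigenvectors therefore move by $O(n^{-10})$. On this set, the Jacobian $\partial\mu_\nu/\partial D_j=\phi_\nu(j)^2$ stays within $O(n^{-8})$ of a fixed block diagonal matrix, whose inverse is $O(n)$ because $b_+^2\ne b_-^2$. By the contraction principle, the image of $D\mapsto\mu$ contains a cube of side $n^{-32}$.\qed

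\subsection{Proof of Lemma \ref{Decay}}
We use the chart of Lemma \ref{BNF}. Write $\partial_uf(U)=\sum_jF_j(\theta)e_j$, and set $V_\infty=-\langle\sum_{j\text{ odd}}F_j\rangle$. Let $a\notin\Sigma$ be such that
\begin{equation}\label{Hyp}
\sup_\theta|\zeta_a-1|\le\tfrac12,\qquad\Big\|\sum_{|k\cdot\omega|>a/2}\widehat E_a(k)e^{ik\cdot\theta}\Big\|_{L^2_{\theta,x}}\le\frac1a,
\end{equation}
where the measure in $\theta$ is normalized. We claim that $|V_a-V_\infty|\le1/a$.

For $|k\cdot\omega|\le a/2$, the multipliers \eqref{Mult} of $E_a^\perp$ have modulus at least $a/2$. Since $\|U\|_\W\le2\rho$, Plancherel's identity gives
\begin{equation*}
\|E_a^\perp\|_{L^2_{\theta,x}}\le a^{-1}\big(C_p\rho^{p-1}\|E_a\|_{L^2_{\theta,x}}+1\big).
\end{equation*}
Thus $\|E_a^\perp\|_{L^2_{\theta,x}}\le2/a$ for small $\rho$. By \eqref{CG}, $\int\partial_uf(U)e_a^2$ differs from $\sum_{j\text{ odd}}F_j$ by at most $C_p\rho^{p-1}/a$. The coefficient of $e_a$ in \eqref{Floq} now gives
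\begin{equation*}
\Big\|i\omega\cdot\partial_\theta\zeta_a-\Big(V_a+\sum_{j\text{ odd}}F_j\Big)\zeta_a\Big\|_{L^2_\theta}\le C_p\rho^{p-1}/a.
\end{equation*}
We divide by $\zeta_a$ and take the mean. Since $\log\zeta_a$ is periodic, the claim follows. As \eqref{Hyp} holds for all large $a$, we get $\mathfrak m(V)<\infty$.

Now consider the torus constructed in Proposition \ref{Step}. For $a\le N^3$, \eqref{Vdiff} gives $a|V'_a-V'_\infty|\le\mathfrak m(V)+o(1)$. For $a\ge N^3$, we check \eqref{Hyp}. By Cauchy's estimates and Lemma \ref{Hom}, both $E'_a$ and the coefficient $\chi'_a$ in \eqref{Corr} are $O(a\eps^{-C})$ on a strip independent of $N$. By Lemma \ref{Reg}, the coefficient of $e_a$ in $\partial_\theta U'$ is $O((N/a)^k)$ for every $k$. So the correction \eqref{Corr} changes $\zeta'_a$ by $o(1)$, and the first condition follows from \eqref{Zeta}. If $|k\cdot\omega'|>a/2$, then $|k|\ge ca/N^2\ge ca^{1/3}$, so the second condition follows from analyticity.\qed

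\end{document}
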